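\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\ord}{\mathrm{ord}\,}
\newcommand{\Spa}{\mathrm{Spa}\,}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\num}[1]{\par\vspace{0.5cm}\noindent\textbf{#1}}
\newcommand{\sub}[1]{\par\vspace{0.2cm}\noindent\textsl{#1}}

\begin{document}

\title{\textbf{Greenberg schemes and the poles of Igusa's $p$-adic zeta functions at all primes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $f$ be a polynomial over the valuation ring of a $p$-adic field. The solutions of $f=0$ modulo the $i$th power of the maximal ideal are the rational points of a variety $G_i$ over the residue field. We prove that Igusa's rationality theorem holds for the individual cohomology groups of the $G_i$, and not only for their alternating sum. The reason is that the cohomology of the \emph{complex} contact loci of $f$ operates on the cohomology of the $G_i$. This also shows that complex topology restricts the poles of Igusa's zeta function $Z_f(s)$. A divisor whose family of complex arcs is homologous to zero contributes no pole, and the real parts of the poles, other than $-1$, lie in an interval defined by the complex jet schemes of $f$. No assumption is made on $p$ or on the reduction of $f$.
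\end{abstract}

\section{Introduction}

\noindent\textbf{(1.1)} Fix a finite extension $K$ of $\Q_p$, with valuation ring $R$, uniformizer $\pi$ and residue field $\F_q$. Let $k$ be an algebraic closure of $\F_q$. For a nonconstant $f\in R[x_1,\ldots,x_n]$, write $M_i$ for the number of zeros of $f$ in $(R/\pi^i)^n$, and put
\[
Z_f(s)=\int_{R^n}|f(x)|^s\,|dx|,\qquad P(t)=\sum_{i\geq 0}M_iq^{-ni}t^i .
\]
With $t=q^{-s}$ we have $(1-t)P(t)=1-tZ_f(t)$.

Choose an embedded resolution $Y\to\mathbb{A}^n_K$ of $f$, composed of blowups with centres over $\{f=0\}$. Let $\sum_{j\in J}N_jE_j$ and $\sum_{j\in J}(\nu_j-1)E_j$ be the divisors of $f$ and of $dx$ on $Y$. Igusa's theorem \cite{Igusa} says that $Z_f(t)\prod_j(1-q^{-\nu_j}t^{N_j})$ is a polynomial.

Many of these factors are superfluous. Segers \cite{Segers} showed that for $n>1$ no pole has real part below $-n/2$; see \cite{SVV} for the motivic version. His theorem holds for every $K$. Finer results on cancellation in higher dimension, such as those of \cite{Veys}, usually rest on Denef's formula \cite{Denef} and so require good reduction. The recent progress on the monodromy conjecture in \cite{BDSZ,BSZ} concerns the motivic zeta function, which also describes only the good primes. Here we compare an arbitrary $p$-adic field directly with $\mathbb{C}$.

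\num{(1.2)} For a perfect $\F_q$-algebra $A$, let $W(A)$ be the ring of ramified Witt vectors, so that $W(\F_q)=R$. The zeros of $f$ in $(W(A)/\pi^i)^n$ are the $A$-points of the Greenberg scheme $G_i\subset\mathbb{A}^{ni}_{\F_q}$, see \cite{Greenberg}. Since $M_i=\#G_i(\F_q)$, Igusa's theorem is a statement about alternating sums of cohomology groups. Our first result, Theorem 5.3, is that the series
\[
\sum_{i,d}\dim H_c^{2ni-d}(G_{i,k},\Q_\ell)\,u^dt^i \qquad (\ell\neq p)
\]
is itself rational, with denominator $(1-t)\prod_j(1-u^{2\nu_j}t^{N_j})$. The theorem also keeps track of the Frobenius eigenvalues in each degree.

\num{(1.3)} Embed $K$ in $\mathbb{C}$. Let $Z_m\subset\mathbb{C}[[v]]^n$ be the set of arcs with $\ord f\geq m$, and put $X_m=Z_m\setminus Z_{m+1}$. If $Z$ is the inverse image of a locally closed subset $Z'$ of $(\mathbb{C}[v]/v^e)^n$, we write $H^d_Z=H^{BM}_{2ne-d}(Z',\Q)$ for the cohomology with supports in $Z$. It does not depend on $e$.

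Let $\Sigma_{j,r}$ be the set of arcs whose lift to $Y$ has order $r\geq1$ along $E_j$ and misses the other components. It has codimension $r\nu_j$, see \cite{ELM}. We call $E_j$ \emph{negligible} if, for some $r$, the closure of $\Sigma_{j,r}$ in $X_{rN_j}$ has class zero in $H^{2r\nu_j}_{X_{rN_j}}$. Theorem 5.4 says that a negligible divisor contributes no pole to $Z_f(s)$, whatever the prime.

Cutting $Z_{m-1}$ by the coefficient of $v^{m-1}$ in $f(x)$ gives a Gysin map
\[
\psi:H^{d-2}_{Z_{m-1}}\to H^d_{Z_m}.
\]
Let $d_m^-\leq\infty$ be the least $d$ for which $\psi$ is not onto, and let $d_m^+$ be the greatest $d$ with $H^d_{Z_m}\neq0$. Put
\[
\beta=\liminf_{m\to\infty}\frac{d_m^-}{2m},\qquad \gamma=\limsup_{m\to\infty}\frac{d_m^+}{2m}.
\]
These numbers depend only on the complex hypersurface. Theorem 5.5 says that the real part of every pole of $Z_f(s)$ lies in $[-\gamma,-\beta]\cup\{-1\}$. We have $\gamma\leq n/2$ for $n>1$, so this refines Segers' bound for $Z_f(s)$ and adds a bound on the other side.

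We do not prove the monodromy conjecture, and we treat only polynomials and the trivial character. The strong form of the conjecture predicts that the real parts other than $-1$ are at most $-\widetilde\alpha$, where $\widetilde\alpha$ is the minimal exponent of $f$; compare \cite{CMN}. By Theorem 5.5, this would follow at every prime from the purely complex inequality $\beta\geq\widetilde\alpha$, which we leave open.

\num{(1.4)} The resolution cuts the arc space into strata. Their cohomology repeats periodically, but the way in which they are glued is not known. The resulting spectral sequence is due to Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BFLN} in the complex case, and we follow them in ordering the strata by a relatively ample divisor. We show that periodicity survives the gluing, by letting a second point of contact with $\{f=0\}$ collide with the first.

Collision of points is the fusion of Beilinson and Drinfeld, which is studied for arc spaces in \cite{BD,KV}. Over $R$ the second point must be a divisor $\pi=[\pi^\flat]$, as in the work of Fargues and Scholze \cite{FS} on affine Grassmannians. This point has characteristic zero, and that is how complex topology enters. We therefore use Scholze's diamonds \cite{Scholze}.

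Section 2 constructs a model of $Y$ by a variant of N\'eron's smoothening; resolution in mixed characteristic is not needed. Section 3 describes the strata, Section 4 defines the collision, and Section 5 contains the theorems.

\section{A model of the resolution}

\noindent\textbf{(2.1)} Put $O=W(k)$. Choose an ideal of $R[x]$, with zero set inside $\{\pi f=0\}$, whose blowup $\cY_0$ has generic fibre $Y$. By a \emph{model} we mean a pair $(\cY,\cU)$ of the following kind. The scheme $\cY$ is obtained from $\cY_0$ by blowups with centres in the special fibre, and $\cU\subset\cY$ is open, is smooth over $R$, contains $Y$ and satisfies $\cU(O)=\cY(O)$. Models exist by N\'eron's smoothening theorem \cite[3.4, Theorem 2]{BLR}.

Let $C$ be a smooth closed subscheme of the special fibre $\cU_s$. Blow up the closure of $C$ in $\cY$, and take the union of $\cU\setminus C$ and the chart over $\cU$ on which $\pi$ generates the ideal of $C$. This is again a model, the \emph{dilatation} along $C$. If $(a,b)$ are \'etale coordinates with $C=\{\pi=b=0\}$, then $(a,b/\pi)$ are coordinates on the new chart. The new special fibre is the disjoint union of $\cU_s\setminus C$ and the special fibre of this chart.

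\num{(2.2) Lemma.} \textsl{Let $\cD\subset\cU$ be a subscheme, smooth over $R$, with $\cD_s$ closed in $\cU_s$. Let $g$ be a section of a line bundle on $\cD$ which defines a smooth, possibly empty, divisor on the generic fibre. After finitely many dilatations with centres in the strict transforms of $\cD$, we can write locally $g=\pi^eg_0$, where $g_0$ and its partial derivatives generate the unit ideal.}

\sub{Proof.} We work near one component of $\cD_s$ at a time, with a presentation $g=\pi^eg_0$ in which $g_0$ is regular. Let $\delta$ be the maximum, over the $O$-points, of the order of the ideal generated by $g_0$ and its partial derivatives. This ideal contains a power of $\pi$, so $\delta$ is finite. We use induction on $\delta$; for $\delta=0$ there is nothing to do.

Let $V\subset\cD_s$ be the zero set of this ideal. If $C=\{\pi=b=0\}$ is a smooth locally closed subset of $V$, then locally $g_0=\pi g_1+g_2$ with $g_2\in(b)^2$. By Noetherian induction, $V$ has a filtration by closed subsets whose differences $C$ are smooth and such that $g_1|_C$ is either invertible or zero. Dilate along these, beginning with the closed one.

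In the first case $g_0/\pi$ is a unit along the new component. In the second case $g_0/\pi^2$ is regular there, and it has a smaller $\delta$ because $\partial/\partial(b/\pi)=\pi\,\partial/\partial b$. Along $\cD_s\setminus V$ we have $\delta=0$. $\qquad\Box$

\num{(2.3) Proposition.} \textsl{There is a model such that the closures $D_j$ of the $E_j$ in $\cU$ form a simple normal crossings divisor relative to $R$.}

\sub{Proof.} Suppose that $D_1,\ldots,D_{r-1}$ have this property. Call a component of $\cU_s$ finished if $D_1,\ldots,D_r$ have it along that component. Suppose that at most $d$ of $D_1,\ldots,D_{r-1}$ pass through any point of an unfinished component. Away from the finished components, let $\cD$ be the union of the $d$-fold intersections; for $d=0$ it is everything. It is smooth along its special fibre. A dilatation with centre in $\cD$ preserves the hypothesis on $D_1,\ldots,D_{r-1}$, because the equations $y_i$ of the $d$ divisors through the centre can be taken among the coordinates $b$.

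Let $y$ be the equation of $D_r$, and apply Lemma 2.2 to $y|_{\cD}$. Then locally $y\equiv\pi^eg_0$ modulo the $y_i$. Now dilate along the whole of $\cD_s$, and repeat this more often than any of the exponents $e$. On the last charts, $y/\pi^e$ is congruent modulo $\pi$ to the pullback of $g_0$ from $\cD_s$, so these components are finished. The unfinished components no longer meet $\cD$. Thus $d$ has dropped, and after the step $d=0$ all components are finished. $\qquad\Box$

\num{(2.4)} We fix such a model. A composition of blowups is a blowup \cite[Tag 080B]{Stacks}, so $\cY$ is the blowup of an ideal $I\subset R[x]$ with zero set inside $\{\pi f=0\}$. We may replace $I$ by $fI$.

For a component $c$ of $\cU_s$, let $\cU_c$ be the open subscheme $Y\cup c$. On $\cU_c$ the divisors of $f$, $dx$ and $I$ have the form
\[
N_c\,c+\sum N_jD_j,\qquad \nu_c\,c+\sum(\nu_j-1)D_j,\qquad w_c\,c+\sum w_jD_j,
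\]
and all $w_j$ are positive. For $\tau=(c,a)$ with $a\in\Z_{\geq0}^J$ we put
\[
N(\tau)=N_c+N\cdot a,\qquad \nu(\tau)=\nu_c+\nu\cdot a,\qquad w(\tau)=w_c+w\cdot a .
\]
The standard basis of $\Z^J$ is denoted by $(\varepsilon_j)$.

\section{Arcs over a family of discs}

\noindent\textbf{(3.1)} Fix $\ell\neq p$ and put $\Lambda=\Z_\ell$. Our diamonds lie over $k$, and we omit Tate twists except when Frobenius matters. Smooth means $\ell$-cohomologically smooth. A smooth map $g$ is \emph{oriented} if an isomorphism $g^!\Lambda\cong\Lambda[2d]$ is given, and \emph{acyclic} if $Rg_!g^!\Lambda\to\Lambda$ is an isomorphism. Pullback along an acyclic map is an isomorphism on cohomology.

We use the following facts from \cite[Sections 23, 24 and 26]{Scholze}. They concern compactifiable maps of finite dimension which are representable in locally spatial diamonds.

(a) Smoothness is stable under composition and base change, and it is $v$-local on the target. If $g$ is smooth and surjective and $g'\circ g$ is smooth, then $g'$ is smooth.

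(b) If $g$ is smooth, then $g^!=g^*\otimes g^!\Lambda$, the complex $g^!\Lambda$ is invertible and commutes with base change, and $g^*$ commutes with direct images.

(c) \'Etale maps, and smooth maps of analytic adic spaces, give oriented smooth maps of diamonds. The affine line and the closed unit disc are acyclic.

If $Z$ is closed in an open subspace $U$, we write $H_Z$ for the cohomology of the fibre of $R\Gamma(U,\Lambda)\to R\Gamma(U\setminus Z,\Lambda)$, tensored with $\Q_\ell$. For analytifications of varieties this is the algebraic cohomology with supports \cite[Section 3.8]{Huber}.

\num{(3.2)} Let $S$ be a perfectoid space over $k$. A \emph{disc} over $S$ is a functor $\B$ from affinoid perfectoid spaces $\Spa(A,A^+)$ over $S$ to $R$-algebras, together with two elements $\xi_1,\xi_2$, subject to three conditions.

(i) The product $\eta=\xi_1\xi_2$ is a nonzerodivisor, and $\B$ is $\eta$-adically complete.

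(ii) Each $\xi_l$ is either $1$, or $\B/\xi_l$ is the affine line over an untilt of $S$.

(iii) Either $\xi_1=\pi$, or $\xi_1=1$ and $\pi$ is invertible in $\B$.

\noindent The disc is \emph{simple} if exactly one of the $\xi_l$ is $1$. The \emph{jet space} is $\cJ=(\B/\eta^e)^n$, where $e$ is always taken large enough. It is a tower of torsors under affine lines, hence smooth, oriented and acyclic over $S$. For the same reason our cohomology groups will not depend on $e$.

Let $\mathbb{C}_p$ be the completed algebraic closure of $K$ and $F$ its tilt. Choose $\pi^\flat\in F$ with $(\pi^\flat)^\sharp=\pi$ and put $\xi=\pi-[\pi^\flat]$. Over $\Spa F$ we have three simple discs:
\[
\begin{array}{lll}
\mbox{the Witt disc} & \B=W(A), & (\xi_1,\xi_2)=(\pi,1),\\
\mbox{the de Rham disc} & \B=B^+_{\mathrm{dR}}(A^\sharp), & (\xi_1,\xi_2)=(1,\xi),\\
\mbox{the formal disc} & \B=A^\sharp[[v]], & (\xi_1,\xi_2)=(1,v).
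\end{array}
\]
The jet spaces of the first are analytifications of Greenberg spaces. Those of the third are analytifications of the usual jet spaces over $\mathbb{C}_p$, so they compute the groups of (1.3), tensored with $\Q_\ell$.

The last two discs are the fibres at $\theta=1$ and $\theta=0$ of the simple disc
\begin{equation}\label{rees}
\B=B^+_{\mathrm{dR}}(A^\sharp)[[v]]/([\theta]v-\xi),\qquad (\xi_1,\xi_2)=(1,v),
\end{equation}
over $S=\Spa F\langle\theta^{1/p^\infty}\rangle$. Condition (i) holds here because $[\theta]v-\xi$ is a nonzerodivisor modulo $v$.

Finally, the \emph{collision disc} lies over $S=\Spa F\times_k\mathrm{Spd}\,\mathcal{O}_F$. We now take $\pi^\flat$ from the second factor, so that it may vanish. We put $(\xi_1,\xi_2)=(\pi,\xi)$, and $\B$ is the $\pi\xi$-adic completion of $W(A^+)[1/[\varpi]]$, where $\varpi$ is a pseudouniformizer of $A$. Over the closed point $s=\{\pi^\flat=0\}=\Spa F$ we have $\B=W(A)$ and $\xi_1=\xi_2=\pi$. Over $S^*=S\setminus\{s\}$ we have $\B=W(A)\times B^+_{\mathrm{dR}}(A^\sharp)$.

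No other discs will be used.

\num{(3.3)} Let $\tau=(c,a)$ and $a'\in\Z_{\geq0}^J$. When $\xi_1=1$ we omit $\tau$ and replace $\cU_c$ by $Y$, and when $\xi_2=1$ we omit $a'$. Put $m_j=\xi_1^{a_j}\xi_2^{a'_j}$.

Let $\cV$ be the scheme over $\B$ which classifies a point $y$ of $\cU_c$ together with trivializations of the $y^*\mathcal{O}(D_j)$ taking the canonical sections to the $m_j$. Locally it is given by $y_j=m_ju_j$, where $y_j$ is an equation of $D_j$ and $u_j$ is invertible. By Proposition 2.3 it is smooth of relative dimension $n$. Under the natural map $g:\cV\to\mathbb{A}^n$, the ideals $(f)$ and $I$ and the Jacobian become
\[
(\xi_1^{N(\tau)}\xi_2^{N\cdot a'}),\qquad(\xi_1^{w(\tau)}\xi_2^{w\cdot a'}),\qquad(\xi_1^{\nu(\tau)}\xi_2^{\nu\cdot a'}).
\]
Write $\cV_e=\cV(\B/\eta^e)$. The \emph{stratum} $\Sigma=\Sigma(\tau,a')$ is the image of $\cV_e$ in $\cJ$. Let $\mathcal{G}\subset\cJ$ be the locally closed subspace on which $I(x)=(\xi_1^{w(\tau)}\xi_2^{w\cdot a'})$. The next lemma is a relative form of the change of variables lemma of \cite{DL,Sebag}.

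\num{(3.4) Lemma.} \textsl{(i) The stratum $\Sigma$ is closed in $\mathcal{G}$.}

\textsl{(ii) It is smooth over $S$, of codimension $\nu(\tau)+\nu\cdot a'$ in $\cJ$, and it has a canonical Thom class. This class commutes with base change. Where $\B$ is a product of two simple discs, it is the product of their Thom classes.}

\textsl{(iii) The map $\cV_e\to\cV_1$ factors through $\Sigma$. For a simple disc, $H^*(\cV_1)\to H^*(\Sigma)$ is an isomorphism.}

\sub{Proof.} (i) A point $x\in\B^n$ above $\mathcal{G}$ has a unique lift $y\in\cY(\B)$. Its homogeneous coordinates are the generators of $I$, evaluated at $x$ and divided by $\xi_1^{w(\tau)}\xi_2^{w\cdot a'}$.

For the Witt disc, the jets in $\mathcal{G}$ whose lift leaves $\cU$ come from a locally closed subscheme of a Greenberg space. It has no $k$-points, so it is empty. Hence, when $\xi_1=\pi$, the lift of a geometric point of $\mathcal{G}$ lies in exactly one $\cU_c$. This decomposes $\mathcal{G}$ into open and closed parts. On the part belonging to $c$, the conditions $y_j\in(m_j)$ are closed. Since all $w_j$ are positive, they force $(y_j)=(m_j)$ for every $j$. So they define $\Sigma$.

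(ii) and (iii). If $V\subset\cV$ is an affine open subscheme with \'etale coordinates, then $V_e\to(\B/\eta^e)^n$ is \'etale. For a simple disc this follows from infinitesimal lifting. For the collision disc it is \cite[Lemma VI.1.13]{FS}, which says that the sections of a separated \'etale cover of such a divisor form an \'etale space over the base. The $V_e$ cover $\cV_e$, because $\cV$ is quasi-projective. So $\cV_e$ is smooth over $S$, of the same dimension as $\cJ$.

Over a geometric point of $S$, the space $\cV_e$ is a tower of affine bundles over a smooth rigid variety, or a product of two such towers, and the coordinates induce its standard orientation. Hence the orientations of the $V_e$ glue. For a simple disc, $\cV_e\to\cV_1$ is a tower of affine bundles and therefore acyclic.

It remains to show that $\cV_e\to\Sigma$ is smooth, acyclic and canonically oriented, of the stated dimension. By the description of the lift in (i), there is an $e_0$ independent of $e$ such that $g(y)$ modulo $\eta^e$ determines $y\in\cV(\B)$ modulo $\eta^{e-e_0}$. This gives the factorization in (iii). We may assume that the Jacobian divides $\eta^{e_0}$ and that $e\geq2e_0$. Then the fibre through $y$ is the kernel of $M=dg(y)$ on $(\B/\eta^{e_0})^n$, which is isomorphic to $Q=\B^n/M\B^n$.

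Let $\xi_l\neq1$ be a factor of the monomial generating $(\det M)$. The lines in the kernel of $M$ modulo $\xi_l$ form a proper space which surjects onto the base. After this $v$-cover and a further localization, column operations bring $M$ into the form $M'\,\mathrm{diag}(\xi_l,1,\ldots,1)$. Then $Q$ is an extension of $\B^n/M'\B^n$ by $\B/\xi_l$. By induction, $Q$ is $v$-locally a successive extension of $\nu(\tau)+\nu\cdot a'$ affine lines. So it is smooth and acyclic.

Such a filtration also orients $Q$. At a geometric point it is a composition series of a module of finite length. Two composition series are linked by exchanges inside semisimple subquotients of length two. Such a subquotient is a product of two affine lines, and an exchange does not alter its orientation. Hence the orientation is independent of the filtration and descends. The compatibilities in (ii) follow from this description. $\qquad\Box$

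\num{(3.5)} For a simple disc, put $Z_i=\{f(x)\in(\eta^i)\}$ and $X_i=Z_i\setminus Z_{i+1}$. The function $f(x)/\eta^i$ modulo $\eta$ on $Z_i$ has zero set $Z_{i+1}$. By Kummer theory it has a class in $H^2_{Z_{i+1}}(Z_i,\Lambda)$, which does not change if the function is multiplied by a unit. Cup product with this class defines $\psi:H_{Z_i}\to H_{Z_{i+1}}$.

For the Witt disc we write $\Sigma_\tau$ for the stratum. Here $\cV_1$ comes from a smooth $\F_q$-variety $T_\tau$, a torus bundle over a stratum of $c$. \emph{It depends only on $c$ and on the support of $a$.} The maps in the proof of Lemma 3.4 come from perfect $\F_q$-schemes in this case, so we get a Galois equivariant isomorphism
\begin{equation}\label{thom}
H^d_{\Sigma_\tau}\cong H^{d-2\nu(\tau)}(T_{\tau,k},\Q_\ell)(-\nu(\tau)).
\end{equation}

\num{(3.6) Proposition.} \textsl{Let $Z$ be a locally closed finite union of strata for the disc (\ref{rees}). Restriction to $\theta=0$ and restriction to $\theta=1$ are both isomorphisms on $H_Z$.}

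\sub{Remark.} We may therefore identify the groups $H_Z$ of the de Rham disc with those of the formal disc. This identification respects Thom classes, changes of supports and $\psi$.

\sub{Proof.} By Lemma 3.4(i), a stratum of $Z$ on which $\ord I$ is maximal is closed in $Z$. The long exact sequences reduce us to a single stratum. There $\cV_1$ is the product of a rigid variety over $\mathbb{C}_p$ with $S$, and $S$ is acyclic. So the claim follows from Lemma 3.4(ii) and (iii). $\qquad\Box$

\section{Collision of a $p$-adic arc and a complex arc}

\noindent\textbf{(4.1)} We first reduce to finitely many strata. Choose a large integer $w_0$, and remove the closed set $\{\ord I>w_0\}$ from the jet space of every simple disc. For the collision disc, remove the closed sets $\{I(x)\subset(\xi_1^w\xi_2^{w'})\}$ with $w+w'=w_0+1$.

Since $I\neq0$, the codimension of the removed set tends to infinity with $w_0$ for the Witt disc and for the formal disc. For these two discs, the groups $H_Z$ are therefore unchanged in any given range of degrees once $w_0$ is large. Each application of this section involves only finitely many degrees and strata, and we choose $w_0$ accordingly.

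In the rest of this section, $\cJ\to S$ is the jet space of the collision disc. Its fibre over $s$ is a jet space of the Witt disc. Its part over $S^*$ is open in the product of the jet spaces of the Witt disc and the de Rham disc.

\num{(4.2) Lemma.} \textsl{For locally closed $Z\subset\cJ$, with parts $Z^*$ over $S^*$ and $Z_s$ over $s$, there are maps $\mathrm{sp}:H_{Z^*}\to H_{Z_s}$ with the following properties. They commute with enlarging the closed support, with restriction to open subsets, and with cup product by classes defined over all of $S$. On a class which extends over $S$, the map $\mathrm{sp}$ is restriction to $s$.}

\sub{Proof.} Let $\iota$ and $\jmath$ be the inclusions of $s$ and $S^*$ in $S$. The space $S$ is an inverse limit of finite covers of the perfectoid open disc with coordinate $\pi^\flat$, and $s$ is the fibre over the origin. So $s$ is not open.

The stalk of $\jmath_*(\Z/\ell^r)$ at $s$ is a filtered colimit of rings of locally constant functions. It is therefore the ring of continuous $\Z/\ell^r$-valued functions on a nonempty profinite set, which is independent of $r$. Evaluation at a point of this set is a retraction of $\Lambda\to H^0(\iota^*R\jmath_*\Lambda)$. A complex of $\Z_\ell$-modules is the sum of its shifted cohomology groups, so this retraction comes from a map $\iota^*R\jmath_*\Lambda\to\Lambda$. We obtain a map $R\jmath_*\Lambda\to\iota_*\Lambda$ which extends $\Lambda\to\iota_*\Lambda$.

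Pull this map back to $\cJ$ and take cohomology with supports in $Z$. By (3.1)(b) the source is $H_{Z^*}$, and the target is $H_{Z_s}$. The stated properties hold because $\mathrm{sp}$ is induced by a map of coefficients. $\qquad\Box$

\num{(4.3)} The closed subspace $\{f(x)\in(\pi^i\xi^m)\}$ of $\cJ$ is $Z_i\times Z_m$ over $S^*$ and $Z_{i+m}$ over $s$. Let $\alpha\in H_{Z_i}$ be a class for the Witt disc, and let $z\in H_{Z_m}$ be a class for the formal disc. We regard $z$ as a class for the de Rham disc by Proposition 3.6, and define
\[
\alpha*z=\mathrm{sp}(\alpha\times z)\in H_{Z_{i+m}}.
\]
The open part on which $f(x)$ generates $(\pi^i\xi^m)$ gives in the same way a product $H_{X_i}\otimes H_{X_m}\to H_{X_{i+m}}$. The two products are compatible with restriction. Moreover,
\begin{equation}\label{gysin}
(\psi\alpha)*z=\psi(\alpha*z)=\alpha*(\psi z).
\end{equation}
To see this, reduce $f(x)/\pi^i\xi^m$ modulo $\pi$ and modulo $\xi$. This gives two functions defined over all of $S$. Over $S^*$ they agree, up to units, with the functions defining $\psi$ on the first and on the second factor. Over $s$ both define $\psi$. Now apply Lemma 4.2.

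\num{(4.4)} Order the pairs $\tau=(c,a)$ first by $w(\tau)$, then by $c$, and then lexicographically by $a$. This order is invariant under translation of $a$, and every element has finitely many predecessors.

Let $Z$ be $Z_i$ or $X_i$ for the Witt disc, and suppose that $\Sigma_\tau\subset Z$. Let $Z^{\geq\tau}$ be the complement in $Z$ of the strata $\Sigma_\sigma$ with $\sigma<\tau$. By Lemma 3.4(i) it is closed in $Z$ and contains $\Sigma_\tau$ as an open subset.

We say that $b\in H^*(T_{\tau,k},\Q_\ell)$ is a \emph{$\tau$-leading term} of $\alpha\in H_Z$ if some class in $H_{Z^{\geq\tau}}$ maps to $\alpha$ and restricts on $\Sigma_\tau$ to the class corresponding to $b$ under (\ref{thom}). The zero class may have nonzero leading terms; these record the gluing of the strata.

\num{(4.5) Proposition.} \textsl{Let $r\geq1$ and $0\leq m\leq rN_j$, and let $z\in H_{Z_m}^{2r\nu_j}$ be the class of the closure of $\Sigma_{j,r}$. Let $\tau=(c,a)$ with $a_j>0$, and put $\tau'=(c,a+r\varepsilon_j)$, so that $T_{\tau'}=T_\tau$. If $b$ is a $\tau$-leading term of $\alpha\in H_{Z_i}$, then $b$ is a $\tau'$-leading term of $\alpha*z\in H_{Z_{i+m}}$. The same holds for $X_i$ and $X_{i+m}$ if $m=rN_j$.}

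\sub{Proof.} Put $w=w(\tau)$ and $w'=rw_j$. For the formal disc, the closure of $\Sigma_{j,r}$ lies in the closed set
\[
Z'=Z_m\cap(\Sigma_{j,r}\cup\{\ord I>w'\}).
\]
Its cycle class in $H_{Z'}$ lifts $z$ and restricts to the Thom class on $\Sigma_{j,r}$. By Proposition 3.6 we have such a lift $\tilde z$ for the de Rham disc as well. Let $\tilde\alpha\in H_{Z_i^{\geq\tau}}$ be a lift of $\alpha$ with leading term $b$.

Inside $\{f(x)\in(\pi^i\xi^m)\}\subset\cJ$, let $\mathcal{Z}$ be the union of the following sets:

-- the closed sets $\{I(x)\subset(\pi^{w+1}\xi^{w'})\}$ and $\{I(x)\subset(\pi^w\xi^{w'+1})\}$;

-- the strata $\Sigma(\sigma,r\varepsilon_j)$ with $\sigma\geq\tau$ and $w(\sigma)=w$;

-- the closed subset $Z_{i+m}^{\geq\tau'}$ of the fibre over $s$.

\noindent By Lemma 3.4(i), the set $\mathcal{Z}$ is closed and $\Sigma=\Sigma(\tau,r\varepsilon_j)$ is open in it. Over $S^*$ it contains $Z_i^{\geq\tau}\times Z'$. Its fibre over $s$ is $Z_{i+m}^{\geq\tau'}$, because the order is translation invariant. So $\mathrm{sp}(\tilde\alpha\times\tilde z)$ is a lift of $\alpha*z$ with supports in $Z_{i+m}^{\geq\tau'}$. We compute its restriction to $\Sigma_s=\Sigma_{\tau'}$.

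Because $a_j>0$, reduction modulo $\pi$ gives a map $\rho:\Sigma\to T_\tau$, defined over all of $S$. Over $s$ it is the projection of $\Sigma_{\tau'}$. Over $S^*$ we have $\Sigma=\Sigma_\tau\times\Sigma_{j,r}$, and the projection of the first factor is a second map to $T_\tau$. The first map uses the coordinate $y_j/\pi^{a_j}\xi^r$ and the second uses $y_j/\pi^{a_j}$. So they differ by the action of the constant $(-\pi^\flat)^r\in F^\times$ on the torus bundle $T_{\tau,F}$. A connected group acts trivially on cohomology, so both maps give the same pullback of $b$.

The restriction of $\tilde\alpha\times\tilde z$ to $\Sigma^*$ is therefore the product of $\rho^*b$ and the Thom class of $\Sigma$. This class extends over $S$. By Lemma 4.2 and Lemma 3.4(ii), its specialization is the product of $b$ and the Thom class of $\Sigma_{\tau'}$.

For the last statement, repeat the argument in the open set on which $f(x)$ generates $(\pi^i\xi^m)$. $\qquad\Box$

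\section{The cohomology of Greenberg schemes and the poles}

\noindent\textbf{(5.1)} We now work with the Witt disc. Let $V$ be a graded Galois stable subspace of $H_Z$, where $Z$ is $Z_i$ or $X_i$. Write $V^\tau\subset H^*(T_{\tau,k},\Q_\ell)$ for the space of $\tau$-leading terms of elements of $V$. We also use this notation for $V=0$.

The images of the $H_{Z^{\geq\tau}}$ filter $H_Z$. By (4.1), this filtration reaches zero in each degree. The graded pieces of the induced filtration on $V$ are the spaces $V^\tau/0^\tau$, shifted and twisted as in (\ref{thom}).

In the Grothendieck ring of $\ell$-adic representations of $\mathrm{Gal}(k/\F_q)$, put $\mathbb{L}=[\Q_\ell(-1)]$. For a graded representation $V$, put $\langle V\rangle=\sum_d[(V^d)^\vee]u^d$. Then
\begin{equation}\label{sum}
\langle V\rangle=\sum_{\Sigma_\tau\subset Z}\langle V^\tau/0^\tau\rangle\,(u^2\mathbb{L}^{-1})^{\nu(\tau)}.
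\end{equation}
Let $\chi(V)$ be obtained from $\langle V\rangle$ by putting $u=-1$ and taking the trace of the geometric Frobenius. By Poincar\'e duality and the trace formula,
\[
(H^d_{Z_i})^\vee=H_c^{2ni-d}(G_{i,k},\Q_\ell)(ni),\quad P(t)=\sum_i\chi(H_{Z_i})t^i,\quad Z_f(t)=\sum_i\chi(H_{X_i})t^i.
\]

\num{(5.2) Lemma.} \textsl{Let $(V_a)$, $a\in\Z_{\geq0}^l$, be an increasing family of subspaces of a finite dimensional vector space. There is an integer $a_0$ such that $V_a$ does not change when a coordinate of $a$ which is at least $a_0$ is increased.}

\sub{Proof.} By Dickson's lemma, each of the finitely many sets $\{a\mid\dim V_a\geq d\}$ has finitely many minimal elements. Take $a_0$ larger than all their coordinates. $\qquad\Box$

\num{(5.3) Theorem.} \textsl{For every $p$-adic field $K$ and every nonconstant $f\in R[x_1,\ldots,x_n]$, the product}
\[
(1-t)\prod_{j\in J}\bigl(1-u^{2\nu_j}\mathbb{L}^{-\nu_j}t^{N_j}\bigr)\ \sum_{i,d}\bigl[H_c^{2ni-d}(G_{i,k},\Q_\ell)(ni)\bigr]\,u^dt^i
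\]
\textsl{is a polynomial in $u$ and $t$.}

\sub{Remark.} Putting $u=-1$ and taking traces gives back the rationality of $P(t)$. Taking dimensions gives the statement in (1.2). In particular, the sum of the compactly supported Betti numbers of $G_i$ is a quasi-polynomial in $i$ for large $i$.

\sub{Proof.} Let $L_i$ be the image of $H_{Z_i}\to H_{X_i}$, and let $(V_i)$ be one of the three sequences $(0)$, $(L_i)$ and $(H_{X_i})$. By (4.3), we have $V_i*z\subset V_{i+m}$ for every $z\in H_{Z_m}$.

Fix $c$ and the support of $a$, so that $T_\tau$ is fixed. Proposition 4.5, with $r=1$ and $m=N_j$, shows that the subspaces $V_{N(\tau)}^\tau$ increase with $a$. By Lemma 5.2 they do not depend on the coordinates $a_j$ beyond some bound. Summing (\ref{sum}) over $i$ therefore leaves only finitely many geometric series. Hence $\sum_i\langle L_i\rangle t^i$ and $\sum_i\langle H_{X_i}\rangle t^i$ are rational, with denominator $\prod_j(1-u^{2\nu_j}\mathbb{L}^{-\nu_j}t^{N_j})$.

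The long exact sequence of $Z_{i+1}\subset Z_i$ gives
\[
\langle H_{Z_i}\rangle-\langle H_{Z_{i+1}}\rangle=(1+u)\langle L_i\rangle-u\langle H_{X_i}\rangle .
\]
Multiply by $t^{i+1}$ and sum over $i$. $\qquad\Box$

\num{(5.4) Theorem.} \textsl{Let $J'$ be the set of $j\in J$ for which $E_j$ is not negligible. Then $Z_f(t)\prod_{j\in J'}(1-q^{-\nu_j}t^{N_j})$ is a polynomial.}

\sub{Remark.} The proof does not use that the $E_j$ are irreducible. So the same set $J'$ works over every finite extension of $K$. By an affine change of variables, it also works for the integral over any open and compact subset of $K^n$, up to a power of $t$.

\sub{Proof.} Let $E_j$ be negligible, and choose $r$ such that the class $z$ of Proposition 4.5 restricts to zero on $X_{rN_j}$. Then $H_{X_i}*z=0$. Write $H^\tau$ for $(H_{X_{N(\tau)}})^\tau$. For $a_j>0$, Proposition 4.5 gives
\[
0^\tau\subset H^\tau\subset0^{\tau'},\qquad\tau'=(c,a+r\varepsilon_j).
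\]
By Lemma 5.2 we have $0^{\tau'}=0^\tau$ as soon as $a_j$ exceeds a bound which is independent of the other coordinates. Such $\tau$ contribute nothing to (\ref{sum}). So no geometric series in the direction $\varepsilon_j$ occurs in $\sum_i\langle H_{X_i}\rangle t^i$. Now apply $\chi$. $\qquad\Box$

\num{(5.5) Theorem.} \textsl{Let $\beta$ and $\gamma$ be the invariants of the complex hypersurface defined in (1.3). Then $Z_f(s)$ has no pole with real part less than $-\gamma$, and $(1-q^{-s-1})Z_f(s)$ has no pole with real part greater than $-\beta$.}

\sub{Remark.} Let $n>1$. The partition in the second proof of \cite[Theorem 2.3]{Segers}, applied to $\mathbb{C}[v]/v^m$ as in \cite{SVV}, cuts the space of solutions into locally closed pieces fibred in affine spaces of dimension at least $n(m-1)/2$. Its compactly supported cohomology therefore vanishes below degree $n(m-1)$. Hence $d_m^+\leq n(m+1)$ and $\gamma\leq n/2$.

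\sub{Proof.} If $\nu_j/N_j>\gamma$, then the complex group $H^{2r\nu_j}_{Z_{rN_j}}$ vanishes for large $r$, so $E_j$ is negligible. The first statement follows from Theorem 5.4.

For the second, fix a real number $b\leq\beta$. In $H_i=H_{Z_i}$, let $K_i$ be the kernel of $\psi$ and let $Q_i=\psi(H_{i-1})$, with $Q_0=0$. For $i\geq1$, the coefficient of $t^i$ in $(1-q^{-1}t)P(t)$ is
\begin{equation}\label{coeff}
\chi(H_i/Q_i)-q^{-1}\chi(K_{i-1}).
\end{equation}
Call a pair $(\tau,i)$ with $0\leq i\leq N(\tau)$ \emph{active} if $H_i^\tau\neq Q_i^\tau$ or $K_i^\tau\neq0_i^\tau$, where $0_i$ is the zero subspace of $H_i$. We claim that $\nu(\tau)\geq bi-\kappa$ for all active pairs, with $\kappa$ a constant.

Fix $c$ and the support of $a$. Every pair $(a,i)$ is obtained from one of finitely many pairs by adding a nonnegative integral combination of the \emph{steps} $(\varepsilon_j,m)$, where $j$ is in the support and $0\leq m\leq N_j$. By (\ref{gysin}), the product $*$ preserves each of the four sequences $(0_i)$, $(K_i)$, $(Q_i)$ and $(H_i)$. By Proposition 4.5, their spaces of leading terms increase with the coefficients of the steps. So Lemma 5.2 applies to all four.

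Consider a step with $\nu_j<bm$. For large $r$, the definition of $\beta$ shows that the class $z\in H^{2r\nu_j}_{Z_{rm}}$ has the form $\psi z'$. By (\ref{gysin}),
\[
H_i*z\subset Q_{i+rm}\qquad\mbox{and}\qquad K_i*z=0 .
\]
Thus $H_i^\tau\subset Q_{i+rm}^{\tau'}$ and $K_i^\tau\subset0_{i+rm}^{\tau'}$. As in the proof of Theorem 5.4, the coefficient of this step is bounded on active pairs. All other steps satisfy $\nu_j\geq bm$, and the claim follows.

There are only finitely many varieties $T_\tau$, and the number of $\tau$ with $\nu(\tau)=l$ grows polynomially in $l$. By (\ref{sum}) and the claim, the absolute value of (\ref{coeff}) is therefore at most $q^{-bi}$ times a polynomial in $i$. Hence $(1-q^{-1}t)P(t)$ converges for $|t|<q^b$. By the relation in (1.1), the function $(1-q^{-s-1})Z_f(s)$ is holomorphic for $\mathrm{Re}(s)>-b$. $\qquad\Box$

\end{document}
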